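# Totally integrable outer length billiards are ellipses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the outer length billiard about a $C^3$ oval is totally integrable only if the oval is an ellipse. This was the last of the four classical planar billiard models for which the question was open. For every other oval we bound from below the measure of the set of points lying on no rotational invariant curve. The method is the weighted Hopf inequality that Bialy used for outer area billiards. It also settles two further problems. We classify the totally integrable planar Minkowski billiards, answering a question of Ostrover, and we prove the outer billiard analogue of the Bialy–Mironov theorem.

## 1. Introduction

An *oval* is a planar convex body $K$ with $C^2$ boundary of positive curvature. A twist map of an annulus is *totally integrable* if the annulus is foliated by continuous rotational (non-contractible) invariant curves.

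An oval carries four classical billiards. Their periodic orbits are the inscribed or circumscribed polygons of critical perimeter or area. Total integrability was understood for three of them.

| Model | Polygons | Totally integrable tables |
|---|---|---|
| Birkhoff | inscribed, perimeter | discs (Bialy [6]) |
| symplectic | inscribed, area | ellipses (Baracco–Bernardi [3]) |
| outer | circumscribed, area | ellipses (Bialy [7]) |
| outer length [2] | circumscribed, perimeter | previously open |

Baracco, Bernardi and Fierobe [4] showed that the outer length billiard of an ellipse is totally integrable. The converse is stated as unknown in [9, §3] and as conjectural in [10]. Rigidity was known under a symmetry assumption: a table with rotational symmetry of order $k\ge3$ and an invariant curve of $k$-periodic points is a disc [9, §5]. Without symmetry, a single such curve does not force an ellipse [10]. The recent preprints [13] on the Birkhoff conjecture concern Euclidean Birkhoff billiards, and we do not use them.

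Write $\mathcal P$ for the phase space and $\mu$ for the invariant area. Let $\mathcal M\subset\mathcal P$ be the set of orbits with nonnegative second variation (§2). It contains every locally minimizing orbit and every rotational invariant curve.

Let $h$ be the support function of $K$, and let $a(x)=\frac12(h(x)+h(x+\pi))$ be its half-width. With $\hat f(n)=\frac1{2\pi}\int_0^{2\pi} fe^{-inx}dx$, put
$$
\mathcal D(K)=\sum_{n\text{ even}}|n|(n^2-1)(n^2-4)\,\big|\widehat{a^2}(n)\big|^2+8(\min a)^2\sum_{n\text{ odd}}|n|(n^4-1)\,|\hat h(n)|^2 .
$$
Then $\mathcal D(K)=0$ exactly when $K$ is an ellipse. Indeed, the second sum vanishes exactly when $h=a$ after a translation. The first vanishes exactly when $a^2$ is a quadratic form in $(\cos x,\sin x)$.

**Theorem A.** *There is an absolute constant $c>0$ such that the outer length billiard of every oval with $C^3$ boundary satisfies*
$$\mu(\mathcal P\setminus\mathcal M)\ \ge\ c\,\mathcal D(K)\,\|h\|_{C^3}^{-3}.$$
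*The following are equivalent: the billiard is totally integrable; all its orbits are locally minimizing; $K$ is an ellipse.*

Our second result concerns Minkowski billiards, in which chords are measured by a possibly non-symmetric norm $N$ whose unit ball is an oval. Ostrover asked whether total integrability of the billiard in the unit ball of $N$ forces $N$ to be Euclidean [1, Bialy's Question 2]. Bialy and Tsodikovich [11] proved this under a rotational symmetry assumption. We treat all norms and all tables.

**Theorem B.** *For the $N$-billiard in an oval $K$ the following are equivalent:*

1. *it is totally integrable;*
2. *$\mu(\mathcal P\setminus\mathcal M)=0$;*
3. *there are $A\in GL_2(\mathbb R)$ and a linear form $\lambda$ such that $AK$ is a round disc and $N(v)=|Av|+\lambda(v)$.*

*If these hold and $K$ is the unit ball of $N$, then $\lambda=0$, so $N$ is Euclidean.*

Finally, Bialy and Mironov [8] proved that a centrally symmetric Birkhoff billiard is an ellipse if the region between the boundary and an invariant curve of 4-periodic points is foliated by invariant curves. The symplectic analogue is in [5]. The outer (area) billiard analogue is posed in [9, §3], in two versions, one for each side of the curve. We prove both. The theorem of [7] requires a foliation of the whole exterior.

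**Theorem C.** *Let $K$ be a centrally symmetric oval whose outer billiard has a rotational invariant curve $\Gamma$ consisting of 4-periodic points. Suppose that either the region between $\partial K$ and $\Gamma$, or the region outside $\Gamma$, is a union of rotational invariant curves. Then $K$ is an ellipse.*

**Method.** The idea we take from [7] is to integrate Hopf's inequality over a non-compact phase space, with a weight that makes the integral finite and sharp on ellipses. For Theorem A the weight is the half-width $a$. It cancels the poles of the generating function at infinity. The Hopf integral then splits into a quadratic form in $a^2$ and a quadratic form in $h-a$, and both have a sign.

## 2. The weighted Hopf inequality

In each model, $\mathcal P$ is a strip $\{0<y-x<\text{const}\}$ modulo a diagonal translation. It carries a $C^2$ generating function $S(x,y)$ with $S_{xy}<0$. The billiard map is
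$$T(x,y)=(y,y'),\qquad S_y(x,y)+S_x(y,y')=0,$$
where $S_x,S_y$ are the derivatives in the first and second arguments. It is a twist diffeomorphism in the coordinates $(x,p)=(x,-S_x)$, and it preserves $d\mu=dx\,dp=-S_{xy}\,dx\,dy$. For a function $\xi$ on $\mathcal P$ we write $\xi^+=\xi\circ T$.

Let $\mathcal M$ be the set of points whose orbit $(x_n)$ satisfies
$$
\sum_n\big(S_{xx}\,\xi_n^2+2S_{xy}\,\xi_n\xi_{n+1}+S_{yy}\,\xi_{n+1}^2\big)\ge0 \tag{1}
$$
for all finitely supported sequences $(\xi_n)$, the derivatives being taken at $(x_n,x_{n+1})$. This set is closed and invariant. Since orbits are critical points of the action $\sum S(x_n,x_{n+1})$, it is unchanged by a $C^2$ reparametrization of $x$.

We use Birkhoff's theorem: a rotational invariant curve of an area-preserving $C^1$ twist map is the graph of a Lipschitz function $p=P(x)$ [12, Ch. I]. The next two lemmas are standard in substance (compare [7, §5]).

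**Lemma 1.** *Let $\Gamma=\{p=P(x)\}$ be a rotational invariant curve and let $G'=P$. Then $W=S(x,y)+G(x)-G(y)$ attains its minimum exactly on $\Gamma$. Hence orbits on $\Gamma$ minimize the action with fixed ends, and $\Gamma\subset\mathcal M$.*

*Proof.* We have $\Gamma=\{y=F(x)\}$, where the increasing homeomorphism $F$ lifts $T|_\Gamma$. By invariance, $W_x=W_y=0$ on $\Gamma$. A monotone graph is rectifiable, so $W$ is constant on $\Gamma$. Since $W_{xy}<0$, the derivative $W_x(x,y)$ has the sign of $F(x)-y$. Thus $x\mapsto W(x,y)$ has a strict global minimum at $F^{-1}(y)$. Finally, the terms in $G$ telescope in the action. ∎

**Lemma 2.** *Let $\xi$ be measurable and vanish almost everywhere outside $\mathcal M$. If each of the three terms below is integrable, then*
$$\int_{\mathcal P}\big(S_{xx}\,\xi^2+2S_{xy}\,\xi\xi^++S_{yy}\,(\xi^+)^2\big)\,d\mu\ge0 .$$

*Proof.* Let $I_1,I_2,I_3$ be the integrals of the three terms. For $\omega\in\mathcal P$, put $\xi_n=\xi(T^n\omega)$ for $1\le n\le k$ and $\xi_n=0$ otherwise. Then (1) holds for almost every $\omega$. Integrating it and using the invariance of $\mu$ gives $kI_1+(k-1)I_2+kI_3\ge0$. Divide by $k$ and let $k\to\infty$. ∎

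## 3. Proof of Theorem A

A point outside $K$ is the intersection of two tangent lines with outer normal angles $x<y<x+\pi$. Put $\tau=\tan\frac{y-x}2$. Primes on $\tau$ denote derivatives in $y-x$, so $\tau'=\frac12(1+\tau^2)$ and $\tau''=\tau\tau'$. For a function $f$ set
$$S[f](x,y)=\big(f(x)+f(y)\big)\tau-\int_x^yf .$$
The generating function of the outer length billiard is $S=S[h]$ [10, §2]. It equals the sum of the two tangent lengths $l_0,l_1$ minus the enclosed arc, and
$$-S_x=l_0\tau,\qquad S_y=l_1\tau,\qquad S_{xy}=-(l_0+l_1)\tau'<0 .$$
Under our hypothesis $h\in C^3$, and $S$ is $C^3$ up to the boundary $y=x$.

### 3.1. The weight

Write $h=a+g$, so that $a(x+\pi)=a(x)>0$ and $g(x+\pi)=-g(x)$. Define
$$q=a^2,\qquad \sigma=S[g],\qquad D=a(x)\partial_x+a(y)\partial_y,\qquad u=DS .$$
Then $u=v+U$, where $U=D\sigma$ and
$$
v=DS[a]=\tfrac12\big(q'(x)+q'(y)\big)\tau+\big(q(y)-q(x)\big)(\tau'-1). \tag{2}
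$$
Note that $v$ depends *linearly* on $q$. Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$.

**Lemma 3.** *For any $\pi$-periodic $q\in C^3$ and $\pi$-antiperiodic $g\in C^3$, the functions $v$ and $\sigma$ extend to $\mathbb T^2$, with*
$$\|v\|_{C^1}\le C\|q\|_{C^3},\qquad\|\sigma\|_{C^2}\le C\|g\|_{C^3}$$
*for an absolute constant $C$. Both change sign when $x$ and $y$ are exchanged. Consequently $u\in C^1(\mathbb T^2)$, $u(y,x)=-u(x,y)$, and $\|Du\|_\infty\le C'\|h\|_{C^3}^3$ with $C'$ absolute.*

*Proof.* The formulas are antisymmetric, and they are doubly periodic because $g$ has mean zero. It remains to examine $y=x+\pi+t$ for small $t$. There $\tau+2/t$ and $\tau'-2/t^2$ are smooth. Up to terms that clearly satisfy the stated bounds, $\sigma$ equals
$$\frac{2(g(x+t)-g(x))}{t}=2\int_0^1g'(x+st)\,ds,$$
and $v$ equals
$$\frac{2(q(x+t)-q(x))}{t^2}-\frac{q'(x)+q'(x+t)}{t}=\int_0^1(1-2s)\,q''(x+st)\,ds .$$
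These are $C^2$ and $C^1$ respectively, with the required bounds. ∎

We bound the following finite quantity from above and from below:
$$E=\iint_{\mathcal P}u_xu_y\,dx\,dy .$$

### 3.2. The upper bound

**Proposition 4.** $E\le C'\|h\|_{C^3}^3\,\mu(\mathcal P\setminus\mathcal M)$.

*Proof.* Use the coordinates $X=\int_0^x dt/a(t)$ and $Y=\int_0^y dt/a(t)$, in which $D=\partial_X+\partial_Y$. Put
$$J=-S_X,\qquad b=-S_{XY}>0,\qquad H=\tfrac12(S_Y-S_X).$$
Then $J^+=S_Y$, $u=J^+-J$, $H=\frac12(J+J^+)$ and $d\mu=b\,dX\,dY=dX\,dJ$. Also
$$S_{XX}=u_X+b,\qquad S_{YY}=u_Y+b. \tag{3}$$

*Step 1: $H$ is almost invariant near infinity.* Let $\varepsilon=\pi-(y-x)$. As $\varepsilon\to0$, both $-S_x$ and $S_y$ equal $2a(x)\tau'+O(\varepsilon^{-1})$. Hence $H\asymp\varepsilon^{-2}$. Similarly $b=O(\varepsilon^{-3})$. Where $\varepsilon$ is bounded away from zero, $H$ is bounded.

We have $T(x,y)=(y,\,x+2\pi-\varepsilon-\varepsilon^+)$, and $u(y,x+2\pi)=-u(x,y)$. Since $u$ is Lipschitz,
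$$H^+-H=\tfrac12(u+u^+)=O(\varepsilon+\varepsilon^+).$$
In particular $H^+-H$ is bounded, so $\varepsilon^+\asymp\varepsilon$ when $H$ is large. Therefore
$$H^+-H=O(H^{-1/2}),\qquad b=O(H^{3/2})\qquad(H\to\infty). \tag{4}$$

*Step 2: the cutoff.* Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $R$ let $\eta=\chi(H/R)$. By (3),
$$S_{XX}\eta^2+2S_{XY}\eta\eta^++S_{YY}(\eta^+)^2=\eta^2Du+u_Y\big((\eta^+)^2-\eta^2\big)+b\,(\eta^+-\eta)^2 .$$
The last two terms are supported in $\{R/2\le H\le3R\}$. This set has measure $O(R)$, because $J-H$ is bounded. On it, (4) gives $\eta^+-\eta=O(R^{-3/2})$ and $b=O(R^{3/2})$, while $u_Y$ is bounded. So both terms have $L^1(\mu)$ norm $O(R^{-1/2})$.

Apply Lemma 2, in the coordinates $X,Y$, to $\xi=\eta\mathbf 1_{\mathcal M}$. Its three terms are bounded and supported in a set of finite measure. Since $\mathcal M$ is invariant, we obtain
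$$\int_{\mathcal M}\eta^2\,Du\,d\mu\ge-O(R^{-1/2}). \tag{5}$$

*Step 3: the integral over all of $\mathcal P$.* By (3), $S_{XX}S_{YY}-S_{XY}^2=u_Xu_Y+b\,Du$. Since $S_X=\frac u2-H$ and $S_Y=\frac u2+H$, this reads
$$(u_Xu_Y+b\,Du)\,dX\wedge dY=dS_X\wedge dS_Y=du\wedge dH .$$
As $\eta$ is a function of $H$, we have $\eta^2\,du\wedge dH=d(u\eta^2\,dH)$. The $C^1$ form $u\eta^2dH$ vanishes near $y=x+\pi$. It also vanishes on $y=x$, where $u=0$. By Stokes' theorem and dominated convergence,
$$\int_{\mathcal P}\eta^2Du\,d\mu=-\iint_{\mathcal P}\eta^2u_xu_y\,dx\,dy\longrightarrow-E\qquad(R\to\infty).$$
Together with (5), this gives
$$E\le\int_{\mathcal P\setminus\mathcal M}\eta^2\,(-Du)\,d\mu+o(1).$$
The bound on $Du$ in Lemma 3 finishes the proof. ∎

### 3.3. The lower bound

**Proposition 5.** $E\ge\frac{\pi^2}{15}\mathcal D(K)$.

*Proof.* The product $u_xu_y$ is symmetric in $(x,y)$, so $E=\frac12\iint_{\mathbb T^2}u_xu_y$. The shift $(x,y)\mapsto(x+\pi,y+\pi)$ preserves $v$ and changes the sign of $U$. So the cross terms integrate to zero, and
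$$E=\tfrac12\iint_{\mathbb T^2}v_xv_y+\tfrac12\iint_{\mathbb T^2}U_xU_y . \tag{6}$$
Put $z=e^{ix}$ and $w=-e^{iy}$. Then
$$\tau=-i\,\frac{w+z}{w-z},\qquad \tau'=-\frac{2zw}{(w-z)^2}.$$

*The even part.* For $q=e^{inx}$ with $n\ge2$ even, (2) gives
$$
\begin{aligned}
v&=\frac n2(w^n+z^n)\frac{w+z}{w-z}-(w^n-z^n)\Big(1+\frac{2zw}{(w-z)^2}\Big)\\
&=\Big(\frac n2-1\Big)(w^n-z^n)+\sum_{j=1}^{n-1}(n-2j)\,z^jw^{n-j}.
\end{aligned}
$$
To check the second equality, put $r=z/w$ and compare coefficients, using $\frac{1+r}{1-r}=1+2\sum_{j\ge1}r^j$ and $\frac r{(1-r)^2}=\sum_{j\ge1}jr^j$. Negative $n$ follow by conjugation, and constant $q$ gives $v=0$.

For real $v$, Parseval's identity gives $\iint v_xv_y=4\pi^2\sum_{j,k} jk\,|\hat v(j,k)|^2$. The $n$-th harmonic of $q$ contributes only frequencies with $j+k=n$. We have
$$\sum_{j=1}^{n-1}j(n-j)=\frac{n^3-n}6,\qquad\sum_{j=1}^{n-1}j^2(n-j)^2=\frac{n^5-n}{30}. \tag{7}$$
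Since $(n-2j)^2=n^2-4j(n-j)$, it follows that
$$\sum_{j=1}^{n-1}j(n-j)(n-2j)^2=\frac{n(n^2-1)(n^2-4)}{30}.$$
Thus, for real $\pi$-periodic trigonometric polynomials $q$,
$$\tfrac12\iint_{\mathbb T^2}v_xv_y=\frac{\pi^2}{15}\sum_{n\text{ even}}|n|(n^2-1)(n^2-4)\,|\hat q(n)|^2. \tag{8}$$
Fejér means and Lemma 3 extend (8) to $q\in C^3$.

*The odd part.* In the coordinates $X,Y$ we have $U=\sigma_X+\sigma_Y$, so
$$U_XU_Y=\sigma_{XY}(\sigma_{XX}+2\sigma_{XY}+\sigma_{YY})+(\sigma_{XX}\sigma_{YY}-\sigma_{XY}^2).$$
The last bracket integrates to zero over the torus, by Parseval's identity. The terms $\sigma_{XY}\sigma_{XX}$ and $\sigma_{XY}\sigma_{YY}$ have equal integrals, by antisymmetry of $\sigma$. Returning to $x,y$, we get
$$
\tfrac12\iint_{\mathbb T^2} U_xU_y=\iint_{\mathbb T^2}\Big(a(x)^2\sigma_{xx}\sigma_{xy}+a(x)a'(x)\,\sigma_x\sigma_{xy}+a(x)a(y)\,\sigma_{xy}^2\Big)dx\,dy. \tag{9}
$$
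The middle term is a $y$-derivative and integrates to zero.

The first term has nonnegative integral for each fixed $x$. Indeed,
$$
\begin{aligned}
\sigma_x&=g'(x)\tau-(g(x)+g(y))\tau'+g(x),\\
\sigma_{xx}&=g''(x)\tau-g'(x)\tau^2+(g(x)+g(y))\tau\tau'.
\end{aligned}
$$
So the function $f=g''(x)+g(x)-\sigma_x$ satisfies $\sigma_{xx}=\tau f$ and $\sigma_{xy}=-f_y$. Hence
$$\int_{x-\pi}^{x+\pi}\sigma_{xx}\sigma_{xy}\,dy=-\int_{x-\pi}^{x+\pi}\tau ff_y\,dy=\frac12\int_{x-\pi}^{x+\pi}\tau'f^2\,dy\ge0 .$$
There are no boundary terms, because $\sigma_{xx}$ is bounded and so $\tau f^2=\sigma_{xx}^2/\tau\to0$ at both ends.

For the third term, take $g=e^{inx}$ with $n\ge1$ odd. Then
$$\sigma=i(w^n-z^n)\frac{w+z}{w-z}-\frac in(w^n+z^n)=i\Big(1-\frac1n\Big)(w^n+z^n)+2i\sum_{j=1}^{n-1}z^jw^{n-j}.$$
By Parseval's identity, (7) and the same approximation argument, the odd part $g$ of $h$ satisfies
$$\iint_{\mathbb T^2}\sigma_{xy}^2=\frac{8\pi^2}{15}\sum_{n\text{ odd}}|n|(n^4-1)\,|\hat h(n)|^2 .$$
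So (9) is at least $(\min a)^2$ times this quantity. Combine this with (6) and (8). ∎

### 3.4. Conclusion

Propositions 4 and 5 give the inequality of Theorem A.

If the billiard is totally integrable, all orbits are minimizing by Lemma 1. If all orbits are locally minimizing, then $\mathcal M=\mathcal P$, so $\mathcal D(K)=0$ and $K$ is an ellipse.

For an ellipse centred at the origin, $g=0$ and $q$ has only the harmonics $0,\pm2$. The formula for $v$ then gives $u=0$. So $J=a(x)p$ is a first integral, and its level curves foliate $\mathcal P$. This recovers the result of [4] and completes the proof. ∎

## 4. Proof of Theorem B

Lemma 1 gives (1)⇒(2). Adding a linear form to $N$ adds a telescoping term to the action and does not change $T$. So under (3) the billiard is the Euclidean billiard in a disc, which gives (3)⇒(1). Now assume (2).

**Normalization.** As in [3], we begin with an affine normalization. We use the position of minimal perimeter [14]. Replacing $(K,N)$ by $(AK,N\circ A^{-1})$ does not change the billiard. The Euclidean perimeter of $AK$ is a proper function of $A\in SL_2(\mathbb R)$, so we may assume that it is minimal at $A=I$.

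Let $\gamma(s)$ be the counterclockwise Euclidean arclength parametrization of $\partial K$, of length $L$. Write $e_\varphi=(\cos\varphi,\sin\varphi)$, $e_\varphi^\perp=e_{\varphi+\pi/2}$ and $\gamma'=e_\psi$. Minimality gives $\oint\langle B\gamma',\gamma'\rangle\,ds=0$ for all traceless $B$, that is, $\oint e^{2i\psi}ds=0$. Hence
$$\oint\sin^2(\psi(s)-\varphi)\,ds=\frac L2\qquad\text{for every }\varphi. \tag{10}$$

**The integrand.** The generating function is $S(x,y)=-N(\gamma(y)-\gamma(x))$. Put $\nu(\varphi)=N(e_\varphi)$ and $\rho=\nu+\nu''>0$. Write $\gamma(y)-\gamma(x)=\ell e_\varphi$ with $\ell>0$. At this vector,
$$\nabla N=\nu e_\varphi+\nu'e_\varphi^\perp,\qquad \nabla^2N=\frac\rho\ell\,e_\varphi^\perp\otimes e_\varphi^\perp .$$
Let $\theta_0=\varphi-\psi(x)$ and $\theta_1=\psi(y)-\varphi$, both in $(0,\pi)$, and put $\delta=\sin\theta_0+\sin\theta_1$. Then
$$-S_{xy}=\frac{\rho\sin\theta_0\sin\theta_1}{\ell},\qquad S_{xx}+2S_{xy}+S_{yy}=-\frac{\rho\,\delta^2}\ell-\langle\nabla N,\gamma''(y)-\gamma''(x)\rangle .$$
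A disc of some radius $r>0$ rolls freely inside $K$, so $\ell\ge2r\sin\theta_i$. All second derivatives of $S$ are therefore bounded.

Let $t=\langle\gamma(x),e_\varphi^\perp\rangle$ be the signed distance of the chord from the origin. The classical formula $d\varphi\,dt=\ell^{-1}\sin\theta_0\sin\theta_1\,dx\,dy$ for the measure on lines gives $d\mu=\rho(\varphi)\,d\varphi\,dt$. In particular $\mu$ is finite.

**Integration.** Fix $\varphi$. As $t$ varies, the two endpoints of the chord together sweep $\partial K$ once. So for any continuous $F$,
$$\int\big(F(y)-F(x)\big)\,dt=\oint F(s)\sin(\psi(s)-\varphi)\,ds .$$
Taking $F=\sin(\psi-\varphi)$ and using (10) gives $\int\delta\,dt=L/2$. Since $\int\ell\,dt$ is the area $|K|$, the Cauchy–Schwarz inequality gives
$$\int\frac{\delta^2}\ell\,dt\ge\frac{L^2}{4|K|}.$$
Taking $F=\langle\nabla N(e_\varphi),\gamma''\rangle$ and using $\gamma''ds=e_\psi^\perp d\psi$ gives
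$$\int\langle\nabla N,\gamma''(y)-\gamma''(x)\rangle\,dt=-\pi\nu(\varphi).$$
Lemma 2 with $\xi=1$ now yields
$$
0\le\int_0^{2\pi}\Big(\pi\nu\rho-\frac{L^2}{4|K|}\rho^2\Big)d\varphi
=-\frac{L^2-4\pi|K|}{4|K|}\int_0^{2\pi}\rho^2d\varphi-2\pi^2\sum_n n^2(n^2-1)|\hat\nu(n)|^2 .
$$
Both terms on the right are nonpositive, the first by the isoperimetric inequality. So both vanish. Thus $K$ is a disc and $\nu$ has only the harmonics $0,\pm1$. After rescaling $A$, this is (3).

Finally, the unit circle of $|v|+\lambda(v)$ has polar equation $r=(1+\lambda(e_\varphi))^{-1}$. It is an ellipse of eccentricity $|\lambda|$, so it is round only if $\lambda=0$. ∎

## 5. Proof of Theorem C

Put the centre of $K$ at the origin of $\mathbb C$, and let $[\cdot,\cdot]$ denote the determinant. Parametrize $\partial K$ by $\gamma(t)$ with $[\gamma,\gamma']=1$. Then $\gamma''=-\kappa\gamma$, where $\kappa=[\gamma',\gamma'']>0$. The outer billiard map is
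$$T:\ M_0=\gamma(t)-s\gamma'(t)\ \longmapsto\ M_1=\gamma(t)+s\gamma'(t),\qquad s>0 .$$
Write $M_0=r_0e^{ix}$ and $M_1=r_1e^{iy}$ with $0<y-x<\pi$.

We use the generating function and the weight of [7]. By [7, §§2–4], the area $S(x,y)=s$ of the triangle $0M_0M_1$ satisfies $S_x=-r_0^2/2$, $S_y=r_1^2/2$ and $S_{xy}<0$. The measure $\mu$ is Lebesgue measure, $d\mu=s\kappa\,ds\,dt$. The weight is $\xi=r_0^{-2}$. The new point is that $\Gamma$ cuts the Hopf integral exactly in half.

**The integrand.** Computing $[M_i,dM_i]$ gives
$$r_0^2\,dx=(1+s^2\kappa)\,dt-ds,\qquad r_1^2\,dy=(1+s^2\kappa)\,dt+ds .$$
This change of variables is nondegenerate up to $s=0$, so the second derivatives of $S$ are bounded on bounded sets. It also shows that $\xi\partial_x+\xi^+\partial_y=(1+s^2\kappa)^{-1}\partial_t$. The integrand of Lemma 2 is therefore
$$\Phi=\frac{\xi\,\partial_tS_x+\xi^+\partial_tS_y}{1+s^2\kappa}=\frac{\partial_t\log(r_1/r_0)}{1+s^2\kappa}.$$

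Let $m=\gamma'/\gamma$. Then $\operatorname{Im}m>0$ and $m'=-\kappa-m^2$. Put
$$\zeta_s=\log\frac{M_1}{M_0}=\log\frac{1+sm}{1-sm},\qquad0<\operatorname{Im}\zeta_s<\pi .$$
From $\partial_t\zeta_s=2sm'/(1-s^2m^2)$ we get
$$\Phi\,d\mu=\Big(\frac{2\kappa}{1+s^2\kappa}-\operatorname{Re}\frac{2\kappa}{1-s^2m^2}\Big)ds\,dt .$$
The density is $O(s^{-2})$ uniformly in $t$, so $\Phi$ is integrable.

Since $\partial_s\zeta_s=2m/(1-s^2m^2)$ and $d\log\gamma'=-(\kappa/m)\,dt$, we have
$$I(s_0):=\int_{s<s_0}\Phi\,d\mu=\oint2\sqrt\kappa\,\arctan(s_0\sqrt\kappa)\,dt+\operatorname{Re}\oint\zeta_{s_0}\,d\log\gamma' . \tag{11}$$
Set $\Lambda=\oint\sqrt\kappa\,dt$. As $\zeta_s\to i\pi$ for $s\to\infty$, we obtain $I(\infty)=\pi(\Lambda-2\pi)$, as in [7].

**The curve $\Gamma$.** Its structure is known ($\partial K$ is a Radon curve, see [9, §3]), and we recall the argument. A 4-periodic orbit makes one turn, because each step turns by less than $\pi$. By Lemma 1, among configurations with $x_{n+4}=x_n+2\pi$, the action over a period is minimized exactly by the orbits on $\Gamma$. Central symmetry preserves the action, so $\Gamma=-\Gamma$.

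The lift $F$ of $T|_\Gamma$ thus commutes with $x\mapsto x+\pi$. Hence $x\mapsto F^2(x)-\pi$ is an increasing involution, so it is the identity. Each orbit on $\Gamma$ is therefore a parallelogram $M_0,M_1,-M_0,-M_1$, with action $4s$. So $s$ is constant on $\Gamma$. After rescaling $K$ we may assume $\Gamma=\{s=1\}$.

Let $f(t)$ be the parameter of the next tangency point along such an orbit. Then
$$\gamma\circ f=\tfrac12(M_1-M_0)=\gamma',\qquad\gamma'\circ f=\tfrac12(-M_0-M_1)=-\gamma .$$
Differentiating gives $f'=\kappa$ and $\kappa\circ f=1/\kappa$. Also $m\circ f=-1/m$, and hence $\zeta_1\circ f=i\pi-\zeta_1$.

**Halving the integral.** Substitute $t\mapsto f(t)$ in (11), with $s_0=1$. The form $\sqrt\kappa\,dt$ is invariant, and $\arctan\sqrt\kappa$ becomes $\frac\pi2-\arctan\sqrt\kappa$. So the first integral equals $\frac\pi2\Lambda$.

The second integral $Z=\oint\zeta_1\,d\log\gamma'$ becomes $\oint(i\pi-\zeta_1)\,d\log\gamma$. Adding the two expressions gives
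$$2Z=-2\pi^2+\oint\log\frac{1+m}{1-m}\,\frac{dm}m=-2\pi^2,$$
by Cauchy's theorem in the upper half-plane. Therefore
$$\int_{s<1}\Phi\,d\mu=\int_{s>1}\Phi\,d\mu=\frac\pi2(\Lambda-2\pi). \tag{12}$$

**Conclusion.** If $\{s<1\}$ is a union of rotational invariant curves, apply Lemmas 1 and 2 to $\xi\mathbf 1_{\{s<1\}}$.

If $\{s>1\}$ is such a union, it is covered by the open regions between $\Gamma$ and these curves, which are bounded and invariant. Take a countable subcover, apply Lemma 2 to $\xi$ restricted to finite unions of its members, and pass to the limit by dominated convergence.

In either case (12) gives $\Lambda\ge2\pi$.

On the other hand, $\oint dt=2|K|$. Also $\oint\kappa\,dt=2|K^\circ|$, since $\gamma'$ traces the boundary of the polar body $K^\circ$ rotated by a right angle. The Blaschke–Santaló inequality states that $|K||K^\circ|\le\pi^2$ for origin-symmetric $K$, with equality only for ellipses. By Cauchy–Schwarz,
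$$2\pi\le\Lambda\le2\sqrt{|K||K^\circ|}\le2\pi .$$
So equality holds, and $K$ is an ellipse. ∎
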